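\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Cp}{\mathrm{Cap}}

\title{Polar sets of self-similar processes with\\ stationary increments in higher order Wiener chaoses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which compact sets are hit by a multidimensional self-similar process with stationary increments whose independent coordinates are multiple Wiener-It\^o integrals of arbitrary orders. For two large classes of kernels, the hitting probability is comparable to a capacity which depends only on the self-similarity exponents. One class contains the Hermite processes, and the other contains the non-causal processes built by Arras on the Riesz kernel. This gives a necessary and sufficient condition for polarity and for the intersection of independent paths, critical cases included.
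\end{abstract}

\section{Introduction and background}

A process is self-similar with stationary increments (SSSI) of exponent $H$ when $\{X_{ct}\}$ has the law of $\{c^HX_t\}$ for every $c>0$, and $\{X_{t+s}-X_s\}$ has the law of $\{X_t\}$ for every $s>0$. These processes are the scaling limits of sums of stationary sequences \cite{Lamperti}. Under long range dependence, the limit often belongs to a Wiener chaos of order $d\geq 2$ \cite{DM,Taqqu}. Mori and Oodaira \cite{MO} gave a general construction of such processes: $X_t$ is the multiple Wiener-It\^o integral $I_d(h_t)$, where, writing $\mathbf t^*=(t,\dots,t)$,
\begin{enumerate}
\item $h_t$ is a symmetric element of $L^2(\R^d)$,
\item $h_{ct}(c\mathbf x)=c^{H-\frac d2}h_t(\mathbf x)$ for $c>0$,
\item $h_{t+s}(\mathbf x)-h_t(\mathbf x)=h_s(\mathbf x-\mathbf t^*)$ for $s,t\geq0$.
\end{enumerate}
Two examples are
\begin{equation}\label{examples}
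\int_0^t\prod_{j=1}^d(s-x_j)_+^{-\frac12-\frac{1-H}{d}}\,ds\qquad\text{and}\qquad\|\mathbf t^*-\mathbf x\|_2^{H-\frac d2}-\|\mathbf x\|_2^{H-\frac d2}.
\end{equation}
The first kernel ($H>\frac12$) defines the Hermite processes, among them the Rosenblatt process ($d=2$). The second one was studied by Arras \cite{Arras}.

The H\"older exponents of these processes are those of fractional Brownian motion \cite{Arras,Ayache}. For a vector of independent coordinates, Arras bounded the Hausdorff dimension of the range from both sides. His bounds agree in the Rosenblatt case (see also \cite{SX}). Smooth densities were recently obtained for the Rosenblatt process in \cite{LNNT} and for all Hermite processes in \cite{Mold}.

A finer description of the range consists in saying which sets it meets. For Brownian motion, Kakutani \cite{Kakutani} showed that a compact set is polar, {\it i.e.} almost surely avoided, exactly when its capacity vanishes. The usual proof rests on the Markov property, which commuting filtrations replace for the Brownian sheet \cite{KS}. For general Gaussian fields, the standard estimates \cite{BLX} bound the hitting probability from below by a capacity and from above by a Hausdorff measure. They leave the critical sets undecided, and even the polarity of a point in the critical dimension requires a separate argument \cite{Tal,DMX,HLX}. A capacity criterion for random closed sets, in terms of local hitting probabilities, is applied to loop soups and SLE in \cite{Loop}. In chaoses of order $d\geq2$, we know of no earlier characterization of the polar sets.

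The aim of this article is to give one. Let $X$ have $N$ independent coordinates of the above form, with arbitrary orders and with exponents $H_1,\dots,H_N\in(0,1)$. Set
\begin{equation}\label{G}
D=\sum_{i=1}^NH_i,\qquad\|x\|=\max_i|x_i|^{1/H_i},\qquad G(x)=1+\int_{\min(\|x\|,1)}^1u^{-D}du,
\end{equation}
and let $1/\Cp(F)$ be the infimum of $\iint G(x-y)\mu(dx)\mu(dy)$ over the probability measures $\mu$ on $F$. When all the exponents equal $H\geq 1/N$, this is, up to constants, the Bessel-Riesz capacity of order $N-1/H$.

Our main results are Theorem \ref{main} and Corollaries \ref{polar} and \ref{inter}. They hold under either of two conditions on the kernels, stated in the next section, and cover both examples in \eqref{examples}. The theorem asserts that
$$C^{-1}\Cp(F)\leq\PP\big(X([1,2])\cap F\neq\emptyset\big)\leq C\,\Cp(F)$$
for all compact sets $F$ in a fixed neighbourhood of the origin. By scaling, an arbitrary compact set is then polar if and only if its capacity is zero. Thus the polar sets depend neither on the orders nor on the kernels.

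The difficulty lies in the upper bound. The process is neither Markov nor Gaussian, and the second kernel in \eqref{examples} is not even causal. We argue by a bootstrap on the best constant $\Lambda$ in a conditional form of the bound. We follow the equilibrium measure of $F$ down the dyadic boxes until half of its potential is spent, and call $Z$ the weighted time spent by the path in the boxes so reached. By a first moment estimate, $Z$ exceeds a small threshold with probability $O(\Cp(F))$. On the other hand, a path which visits one of these boxes has had many chances to visit the others, so that $Z$ then rarely stays below the threshold. This is Lemma \ref{witness}, the key of the proof, and it only involves the law of $X$ at three times. It leads to $\Lambda\leq C+\Lambda/2$.

The description of capacity by conductances on a tree comes from Lyons \cite{Lyons} and Peres \cite{Peres}. Splitting a survival event according to the size of an intermediate population, in order to close an induction, is an idea used by Kozma and Nachmias \cite{KN} in percolation.

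The article is organized as follows. Section \ref{sec:def} contains the assumptions. In Section \ref{sec:noise}, we split the noise into a revealed and a hidden part. Section \ref{sec:dens} deals with conditional densities, and Section \ref{sec:hit} with hitting probabilities and polar sets.

\section{Definitions and notations}\label{sec:def}

A {\it kernel} of order $d\geq1$ and exponent $H\in(0,1)$ is a nonzero family $(h_t)_{t\geq0}$ with properties 1, 2 and 3. Write $\Sigma\xi=\xi_1+\dots+\xi_d$. Computing $h_{t+1}$ in two ways from property 3 shows that the Fourier transform of $h_t$ has the form
\begin{equation}\label{spectral}
\hat h_t(\xi)=(e^{-it\Sigma\xi}-1)\,\kappa(\xi).
\end{equation}
The function $\kappa$ is homogeneous of degree $-H-\frac d2$, and locally square integrable outside the hyperplane $\{\Sigma\xi=0\}$. We consider a spectral condition and a causal one.
\begin{itemize}
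\item[(S)] The restriction of $\kappa$ to the unit sphere is in $L^{2+\varepsilon}$ for some $\varepsilon>0$.
\item[(C)] $h_t$ vanishes outside $(-\infty,t]^d$, and $\|h_1\mathbf 1_{\{\min_jx_j<-K\}}\|_2\leq CK^{-\varepsilon}$ for some $\varepsilon>0$ and all $K\geq1$.
\end{itemize}
For the second kernel in \eqref{examples} with $d\geq2$, $\kappa$ is a nonzero multiple of $\|\xi\|_2^{-H-d/2}$, so that (S) holds. More generally, the kernels satisfying (S) are dense, for the norm $\|h_1\|_2$, among all kernels of given order and exponent.

Condition (C) holds for the symmetrization of $\int_0^t\prod_j(s-x_j)_+^{-\beta_j}ds$ whenever $\beta_j>\frac12$ and $\sum_j(2\beta_j-1)<1$. Indeed, before symmetrization, the squared norm on $\{x_1<-K\}$ is at most
$$CK^{1-2\beta_1}\int_0^1\!\!\int_0^1\prod_{j\geq2}|s-s'|^{1-2\beta_j}\,ds\,ds'.$$
This covers the Hermite processes and their generalizations with unequal $\beta_j$ (see \cite{BT}).

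\medskip
\noindent\textbf{Standing assumption}: The coordinates of $X=\{X_t:t\geq0\}$ are $I_{d_i}(h^i_t)$, $1\leq i\leq N$, where the integrals are taken with respect to independent two-sided Brownian motions. The kernel $h^i$ has order $d_i$ and exponent $H_i$. Either all the kernels satisfy (S), or all of them satisfy (C).

\medskip
We use continuous versions throughout. Unless stated otherwise, $C$ denotes constants depending only on the kernels, and $\asymp$ means equality up to such constants. We denote by $\mathcal P_r$ the sum of the chaoses of order at most $r$ of the $N$ Brownian motions. On $\mathcal P_r$, the $L^s$ norms, $1\leq s<\infty$, are equivalent \cite[Theorem 5.10]{Janson}. The same is true conditionally on any subspace of the first chaos, because an element of $\mathcal P_r$ is a polynomial of degree at most $r$ in the remaining noise.

Let $H_*=\min_iH_i$. For $u>0$, let $u^{\bH}$ be the diagonal matrix with entries $u^{H_i}$, and let $|x|_u=\max_iu^{-H_i}|x_i|$. A {\it box of level} $k\geq0$ is a product of half-open dyadic intervals of lengths $2^{-\lceil kH_i\rceil}$. It has diameter at most $1$ for $|\cdot|_{2^{-k}}$, volume $v_k\asymp2^{-kD}$, and at most $2^N$ children of level $k+1$. The level is regarded as part of the box. We set
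$$r_k=\frac{2^{-k}}{v_k},\qquad\cT_j(\mu)=\sum_{l\geq j}r_l\sum_{Q\text{ of level }l}\mu(Q)^2,\qquad\Gamma_j(x)=\int_0^{2^{-j}}\frac{u^{-D}\,du}{(1+|x|_u)^{N+1}}.$$

\begin{lem}\label{energy}
For every finite measure $\mu$ on $\R^N$ and every $j\geq0$,
$$\iint\Gamma_j(x-y)\,d\mu\,d\mu\leq C\cT_j(\mu),\qquad\cT_0(\mu)\leq C\iint G(x-y)\,d\mu\,d\mu.$$
If $\mu$ is uniform on each box of level $j$, then $\cT_j(\mu)$ is twice its first term.
\end{lem}
\textbf{Proof}: Index the boxes of level $l$ by $\mathbb Z^N$. If $u\in[2^{-l-1},2^{-l}]$ and $x,y$ lie in the boxes of indices $m,m'$, then $1+|m-m'|_\infty\leq C(1+|x-y|_u)$. The first bound follows from $2\mu(Q)\mu(Q')\leq\mu(Q)^2+\mu(Q')^2$. Two points of a box of level $l$ satisfy $\|x-y\|\leq2^{-l}$, and $\sum_lr_l\mathbf 1_{\{\|x\|\leq2^{-l}\}}\leq CG(x)$. This gives the second bound. In the last case, the term of level $l$ is $2^{j-l}$ times the term of level $j$. $\Box$

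\section{Decomposition of the noise}\label{sec:noise}

The letters $I,J$ denote closed dyadic intervals in $[1,3]$. We write $I=[t_I,t_I+|I|]$ and $I^*=[t_I,t_I+2|I|]$. Define a subspace of $L^2(\R)$ by
$$\mathfrak U_I=\begin{cases}\{f:\hat f=0\text{ on }[-1/|I|,1/|I|]\}&\text{under (S)},\\ \{f:f=0\text{ on }(-\infty,t_I-|I|]\}&\text{under (C)}.\end{cases}$$
Let $\mathcal U_I$ be the $\sigma$-field generated by the Wiener integrals of the elements of $\mathfrak U_I$ with respect to the $N$ Brownian motions. Let $\cE_I$ be generated in the same way by $\mathfrak U_I^\perp$. We think of $\cE_I$ as revealed and of $\mathcal U_I$ as hidden. The following facts are immediate.
\begin{itemize}
\item $\cE_I$ and $\mathcal U_I$ are independent, and all the associated conditional expectations commute.
\item If $J\subset I^*$ and $|J|\leq|I|$, then $\cE_I\subset\cE_J$ and $\mathcal U_J\subset\mathcal U_I$.
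\item The family $\{\cE_I\}$ is totally ordered by inclusion.
\end{itemize}
We decompose the process as
$$X=P^I+R^I,\qquad P^I_t=\E[X_t\,|\,\mathcal U_I].$$
For a process $Y$, let $\mathbf v_J(Y)\in\R^{2N}$ be the vector
$$\Big(|J|^{-\bH}(Y_{t_J+|J|}-Y_{t_J}),\ |J|^{-\bH}(Y_{t_J}-\E[Y_{t_J}|\cE_J])\Big).$$
The next lemma says that $R^I$ is smoother than $X$ on $I^*$.

\begin{lem}\label{decay}
There is $\theta>0$ such that, for $I\subset[1,2]$, $J\subset I^*$ and $|J|\leq|I|$,
$$\|\mathbf v_J(X)\|_{L^2}\leq C,\qquad\|\mathbf v_J(R^I)\|_{L^2}\leq C(|J|/|I|)^{2\theta}.$$
\end{lem}
\textbf{Proof}: Consider one coordinate and put $\rho=|J|/|I|$. Assume (S). Passing from $X$ to $R^I$ restricts the kernel \eqref{spectral} to $\{\min_j|\xi_j|\leq1/|I|\}$. Subtracting $\E[\,\cdot\,|\cE_J]$ restricts it to $\{\max_j|\xi_j|>1/|J|\}$. By scaling, both components of $\mathbf v_J(R^I)$ have variance at most
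$$C\int_{\min_j|\xi_j|\leq\rho}\min(1,\|\xi\|_2^2)\,|\kappa(\xi)|^2d\xi\leq C\int_0^\infty\min(1,u^2)\min(1,\rho/u)^{4\theta}\frac{du}{u^{2H+1}}.$$
Here we used polar coordinates and H\"older's inequality on the sphere, with $\theta$ small. For $2\theta<1-H$, the last integral is at most $C\rho^{4\theta}$. Without the restriction on $\min_j|\xi_j|$, the same computation bounds $\mathbf v_J(X)$.

Assume (C), and let $Y$ be $X$ or $R^I$. Since $Y_{t_J-|J|}$ is $\cE_J$-measurable, it suffices to bound the increments of $Y$ over $J$ and over $[t_J-|J|,t_J]$. For $X$, this is self-similarity. For $R^I$, the kernel is restricted to $\{\min_jx_j<t_I-|I|\}$. After rescaling, we apply (C) with $K=\rho^{-1}-1$, or the bound for $X$ if $\rho=1$. $\Box$

\medskip
We fix an even integer $p$ and an integer $q$ such that
\begin{equation}\label{pq}
p\,\theta>2N+1,\qquad qH_*>2N+1.
\end{equation}
For $I\subset[1,2]$, define a seminorm by
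$$[Y]_I^p=\sum_{J\subset I^*,\,|J|\leq|I|}(|I|/|J|)^{p\theta}\,\|\mathbf v_J(Y)\|_{\ell^p}^p.$$
Writing an interval as a union of dyadic intervals gives, for continuous $Y$,
\begin{equation}\label{chain}
|Y_t-Y_s|_{|t-s|}\leq C(|t-s|/|I|)^\theta\,[Y]_I,\qquad s,t\in I^*.
\end{equation}
By Lemma \ref{decay}, $[R^I]_I^p$ belongs to a fixed space $\mathcal P_r$ and has mean at most $C$. We set
$$\sigma_I=\big(1+\E\big[[R^I]_I^p\,\big|\,\cE_I\big]\big)^{1/p},\qquad x_I=\E[X_{t_I}|\cE_I],\qquad O_I=1+\sup_{t\in I}|X_t-x_I|_{|I|}.$$
Thus $x_I$ predicts the position of the path during $I$, and $\sigma_I$ measures how much the revealed noise perturbs the path.

\begin{prop}\label{sigma}
Let $J\subset I\subset[1,2]$, $s,t\in I^*$ and $r\geq1$. Then $\E[\sigma_I^r]\leq C_r$ and
\begin{gather}
\E\big[[R^I]_I^r+O_I^r+|X_t-X_s|_{|t-s|}^r\,\big|\,\cE_I\big]\leq C_r\sigma_I^r,\label{mom}\\
\E[\sigma_J^r\,|\,\cE_I]\leq C_r\big(1+(|J|/|I|)^\theta\sigma_I\big)^r.\label{contr}
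\end{gather}
\end{prop}
\textbf{Proof}: The bounds on $\E[\sigma_I^r]$ and on $[R^I]_I$ follow from the equivalence of moments. The contributions of $R^I$ to the other terms of \eqref{mom} are at most $C[R^I]_I$, by \eqref{chain}. The process $P^I$ is centred and independent of $\cE_I$. Its increments are smaller in $L^2$ than those of $X$, and $P^I_{t_I}=\E[X_{t_I}-x_I|\mathcal U_I]$. Hence its contributions have bounded moments, by Lemma \ref{decay} and Kolmogorov's criterion.

Next, $R^J=R^I+(P^I-P^J)$, so that
$$[R^J]_J\leq(|J|/|I|)^\theta[R^I]_I+[P^I-P^J]_J.$$
We have $\mathbf v_{J'}(P^I-P^J)=\E[\mathbf v_{J'}(R^J)|\mathcal U_I]$ for every $J'$. The last seminorm is therefore independent of $\cE_I$, and has bounded moments by Jensen's inequality. This proves \eqref{contr} for $r\geq p$, hence for all $r$. $\Box$

\section{Conditional densities}\label{sec:dens}

We need density bounds which are uniform in the revealed noise and in the time points. We obtain them from Weyl differencing, used for characteristic functions by G\"otze \cite{Gotze}, and from an induction on the degree, related to those of \cite{HMP,Mold}.

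Say that a $d$-linear form $T$ on $\R^n$ is {\it $(\varepsilon,\lambda)$-diagonal} if there are $\lambda_1,\dots,\lambda_n\geq\lambda$ such that $|T_{j\dots j}|\geq\lambda_j$ for all $j$, while all the other coefficients satisfy $|T_{j_1\dots j_d}|\leq\varepsilon\lambda_{j_d}$.

\begin{lem}\label{multi}
Let $d\geq1$ and $\beta>0$. There are $n$, $\varepsilon>0$ and $C$ such that every $(\varepsilon,\lambda)$-diagonal $d$-linear form on $\R^n$ satisfies
$$0\leq\E\,e^{iT(g^1,\dots,g^d)}\leq C\lambda^{-\beta},$$
where $g^1,\dots,g^d$ are independent standard Gaussian vectors.
\end{lem}
\textbf{Proof}: The expectation equals $\E\exp(-\frac12\|T(g^1,\dots,g^{d-1},\cdot)\|_2^2)$, and similarly for the other arguments. It can thus only increase when one argument is composed with a linear contraction. In particular, we may assume that $\lambda_j=\lambda$ for all $j$. The case $d=1$ is clear.

Let $n',\varepsilon'$ be suitable for $d-1$. Take an integer $m>\beta$, $n=mn'$ and $2n\varepsilon\leq\min(1,\varepsilon')$. Split the indices into $m$ blocks of size $n'$, and let $e_l$ be the normalized indicator of block $l$. By projection, we may replace $g^d$ with $\sum_l\gamma_le_l$, where $\gamma$ is standard Gaussian in $\R^m$. Given $\gamma$, project the other arguments on a block where $|\gamma_l|$ is maximal. The resulting $(d-1)$-linear form is $(\varepsilon',\lambda|\gamma|_\infty/(2\sqrt{n'}))$-diagonal. We conclude since $\E|\gamma|_\infty^{-\beta}<\infty$. $\Box$

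\medskip
Let $I\subset[1,2]$ and let $t_1<t_2<t_3$ be points of $I^*$. Put $t_0=0$ under (S) and $t_0=t_I-|I|$ under (C). Set $\ell_1=|I|$, $\ell_2=t_2-t_1$ and $\ell_3=t_3-t_2$.

\begin{lem}\label{diag}
Let $h$ be one of our kernels, and let $n\geq1$, $\varepsilon>0$. There is $\lambda>0$ with the following property. For all $I,t_1,t_2,t_3$ as above and every unit vector $c\in\R^3$, the space $\mathfrak U_I$ contains an orthonormal family $(e^i_j)_{i\leq d,\,j\leq n}$ such that
$$T_{j_1\dots j_d}=\langle f,e^1_{j_1}\otimes\dots\otimes e^d_{j_d}\rangle,\qquad f=\sum_{l=1}^3c_l\,\ell_l^{-H}(h_{t_l}-h_{t_{l-1}}),$$
is $(\varepsilon,\lambda)$-diagonal.
\end{lem}
\textbf{Proof}: Otherwise, there is a sequence of configurations whose $m$-th term fails with $\lambda=1/m$. We pass to subsequences freely. Assume that $c$ converges, and choose $l$ with $\lim c_l\neq0$. An affine change of variable brings $t_l$ to $0$ and $\ell_l$ to $1$. Then $\mathfrak U_I$ contains the functions with spectrum outside $[-2,2]$ under (S), and the functions supported in $(-\frac12,\infty)$ under (C).

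By \eqref{spectral}, $\hat f(\xi)=\hat\alpha_m(\Sigma\xi)\kappa(\xi)$, where $-\alpha_m$ is the derivative of the step function $\sum_{l'}c_{l'}\ell_{l'}^{-H}\mathbf 1_{[t_{l'-1},t_{l'}]}$. Assume that all the $t_{l'}$ and $\ell_{l'}$ have limits, possibly infinite. The terms for which $\ell_{l'}$ tends to $0$ or $\infty$ contribute $o(1)$ to $\hat\alpha_m$, locally uniformly. The atoms escaping to infinity vanish weakly, by the Riemann-Lebesgue lemma. Hence $\hat\alpha_m$ converges to some $\hat\alpha$ against integrable functions with compact support, where $\alpha$ has finitely many atoms. The limiting step function equals $\lim c_l$ on $(-1,0)$ and vanishes near $+\infty$. So $\alpha$ has an atom of mass $\alpha_*\neq0$ at some $t_*\geq0$.

Choose a point $\xi^0$ in the essential support of $\kappa$ such that $\sum_{i\in S}\pm\xi^0_i\neq0$ for all nonempty $S$ and all signs. Choose small intervals $\Omega_i$ around the $\xi_i^0$, on whose closures these sums still do not vanish. Tensor products are total in $L^2(\prod_i\Omega_i)$. Taking real and imaginary parts, we find real Schwartz functions $u_i$ of norm one, with spectrum in $\Omega_i\cup-\Omega_i$, such that
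$$\int\kappa(\xi)\prod_i\overline{\hat u_i(\xi_i)}\,d\xi\neq0.$$
Let $e_j^i(x)=\rho^{-j/2}u_i((x-t_*)/\rho^j)$. For small $\rho$, these functions have disjoint spectra.

Compute the coefficients $T_{j_1\dots j_d}$ by Plancherel's formula, with $\alpha$ in place of $\alpha_m$. Substitute $\xi=\rho^{-j}\zeta$, where $j=\max_ij_i$. By homogeneity, a factor $\rho^{jH}$ comes out. For a diagonal coefficient, the remaining integral tends as $\rho\to0$ to a nonzero multiple of $\alpha_*$, by the Riemann-Lebesgue lemma. For any other coefficient, the integrand is supported in a set of measure $O(\rho)$ inside a fixed compact set avoiding $\{\Sigma\zeta=0\}$. The integral then tends to $0$, by the Cauchy-Schwarz inequality. As $\rho^{jH}\leq\rho^{j_dH}$, the form is diagonal in our sense for small $\rho$, with room to spare and with $\lambda_j$ proportional to $\rho^{jH}$.

Fix such a $\rho$. The coefficients for $\alpha_m$ converge to those for $\alpha$. Under (S), the $e_j^i$ belong to $\mathfrak U_I$ if $\rho$ is small, and we have a contradiction. Under (C), we first truncate them to $(-\frac12,\infty)$ and orthonormalize them again. This changes them in $L^2$ by less than any power of $\rho$. Since $\|f\|_2\leq C$ in this case, the contradiction persists. $\Box$

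\begin{prop}\label{density}
Let $V=(V_1,V_2,V_3)\in\R^{3N}$ be the vector
$$\big(\ell_1^{-\bH}X_{t_1},\ \ell_2^{-\bH}(X_{t_2}-X_{t_1}),\ \ell_3^{-\bH}(X_{t_3}-X_{t_2})\big),$$
and let $W\in\mathcal P_r$. The measure $\E[W\,;V\in dx\,|\,\cE_I]$ has a density whose supremum and Lipschitz constant are at most $C_r\E[W^2|\cE_I]^{1/2}$. The same holds for the subvectors of $V$.
\end{prop}
\textbf{Proof}: By Fourier inversion, it suffices to show that
\begin{equation}\label{cf}
\big|\E[We^{i\langle\zeta,V\rangle}|\cE_I]\big|\leq C_r\|\zeta\|_2^{-3N-2}\,\E[W^2|\cE_I]^{1/2}.
\end{equation}
Freeze the revealed noise. Note that $X_{t_0}$ is then constant.

Take first $W=1$. Choose a coordinate of $X$ whose three dual variables have the largest norm. Let $d$ be its order, and apply Lemma \ref{diag} with the $n,\varepsilon$ given by Lemma \ref{multi} for $\beta=2^d(3N+2)$. Let $g^i\in\R^n$ be the vector of the Wiener integrals of $e^i_1,\dots,e^i_n$, and freeze all the noise orthogonal to these. Then $\langle\zeta,V\rangle$ is a polynomial $\Pi(g^1,\dots,g^d)$ of degree at most $d$. Its monomials involving all the $g^i$ make up an $(\varepsilon,\lambda')$-diagonal multilinear form $T'$, with $\lambda'\geq C^{-1}\|\zeta\|_2$.

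Let $\nabla_i$ be the difference between the values at two independent copies of $g^i$. Applying the Cauchy-Schwarz inequality $d$ times gives
$$|\E e^{i\Pi}|^{2^d}\leq\E e^{i\nabla_1\cdots\nabla_d\Pi}=\E\exp\big(i2^{d/2}T'(g^1,\dots,g^d)\big).$$
Lemma \ref{multi} now yields \eqref{cf} for $W=1$. This bound uses only the part of top degree of $\Pi$.

In general, let $\mathcal M$ be the Mehler operator of the hidden noise,
$$\mathcal M\Phi(\omega)=\E'\,\Phi\big((\omega+\omega')/\sqrt2\big).$$
It is symmetric and multiplies the $j$-th chaos by $2^{-j/2}$. Thus $W=\mathcal M\tilde W$ with $\|\tilde W\|_2\leq2^{r/2}\|W\|_2$, and
$$\E[We^{i\langle\zeta,V\rangle}]=\E[\tilde W\,\mathcal Me^{i\langle\zeta,V\rangle}].$$
The previous bound applies pointwise to $\mathcal Me^{i\langle\zeta,V\rangle}$, because the substitution only multiplies the part of top degree by $2^{-d/2}$. $\Box$

\medskip
We record two consequences. First, take $W=(1+\|V_3\|_2^2)^{N+1}$ and use \eqref{mom}. For some $r$, the conditional density of $V$ at $(x_1,x_2,x_3)$ is at most
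\begin{equation}\label{tail}
C\sigma_I^r(1+|x_3|_1)^{-N-1}.
\end{equation}
In the same way, that of $(V_1,V_2)$ is at most $C\sigma_I^r(1+|x_2|_1)^{-N-1}$.

Second, $X_1$ and its coordinates have bounded Lipschitz densities. The law of a variable in a Wiener chaos is supported by an interval, and a Lipschitz density is positive in the interior of this interval \cite[Propositions 2.1.7 and 2.1.8]{Nualart}. The coordinates being centred and independent, the density $\varphi$ of $X_1$ satisfies, for some $\rho_0>0$,
\begin{equation}\label{pos}
\varphi\geq\varphi(0)/2>0\quad\text{on }[-2\rho_0,2\rho_0]^N.
\end{equation}

\begin{lem}\label{factor}
Given $\sigma_0$ and $\eta>0$, there is $\rho>0$ such that the following holds on $\{\sigma_I\leq\sigma_0\}$. Let $t\in I\subset[1,2]$ and $t<s<s'$, with $s-t\leq\rho(s'-t)$ and $s'-t\leq\rho|I|$. Given $\cE_I$, the density of
$$\big(|I|^{-\bH}X_t,\ (s-t)^{-\bH}(X_s-X_t),\ (s'-t)^{-\bH}(X_{s'}-X_t)\big)$$
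is uniformly within $\eta$ of $f\otimes\varphi\otimes\varphi$, where $f$ is the conditional density of the first component. The same holds with the middle component removed.
\end{lem}
\textbf{Proof}: This vector is the image of $V$ under a linear map which is bounded and has a bounded inverse. Both densities are therefore $C$-Lipschitz. By testing against a mollifier, it suffices to show that their Wasserstein distance tends to $0$ with $\rho$, uniformly.

Choose $J\subset I$ containing $t$, with $|J|\asymp\sqrt\rho\,|I|$. Replace $X_t$ with $x_J$ in the first component, and $X$ with $P^J$ in the other two. By \eqref{chain} and Proposition \ref{sigma}, the error has conditional mean $O(\rho^{H_*/2}+\rho^{\theta/2})$. The last two components are now independent of $\cE_J$, which contains $\cE_I$ and determines $x_J$.

By the same estimate without conditioning, their joint law is close to that of $(u^{-\bH}X_u,X_1)$, where $u=(s-t)/(s'-t)\leq\rho$. Up to a small error in $L^2$, $X_1$ depends only on the frequencies of the noise with modulus in $[1/K,K]$, for $K$ large. By scaling, the same holds for $u^{-\bH}X_u$ with $[1/(Ku),K/u]$. These bands are disjoint, and so the approximations are independent, once $u<K^{-2}$. $\Box$

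\section{Hitting probabilities and polar sets}\label{sec:hit}

A {\it cell} of level $k$ is a pair $(I,Q)$, where $I\subset[1,2]$ has length $2^{-k}$ and $Q$ is a box of level $k$. Its {\it subcells} are the cells $(J,S)$ such that $J\subset I$ and $S$ is a descendant of $Q$. Let $y_Q$ be the centre of $Q$, and set
$$\Delta(I,Q)=|x_I-y_Q|_{|I|},\qquad\Psi(I,Q)=\sigma_I^p\Big(1+\frac{\Delta(I,Q)}{\sigma_I}\Big)^{-q}.$$

\begin{lem}\label{weight}
There are $m\geq1$ and $\sigma_0\geq1$ such that, for every cell $(I,Q)$ of level $k$ and every subcell $(J,S)$ of level $l$:
\begin{enumerate}
\item[(a)] $\PP(X(I)\cap Q\neq\emptyset\,|\,\cE_I)\leq C\Psi(I,Q)$.
\item[(b)] If $l=k+m$, then on $\{\sigma_I>\sigma_0\}\cup\{\Delta(I,Q)>\sigma_0\sigma_I\}$,
$$\E[\Psi(J,S)|\cE_I]\leq\tfrac12\,2^{-(2N+1)m}\,\Psi(I,Q).$$
\item[(c)] On $\{\sigma_I\leq\sigma_0\}$, $\ \E[(\sigma_J+\Delta(J,S))\Psi(J,S)|\cE_I]\leq Cv_l/v_k$.
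\end{enumerate}
\end{lem}
\textbf{Proof}: Write $\sigma,\Delta,\Psi$ for the quantities attached to $(I,Q)$, and use primes for $(J,S)$. If $X(I)$ meets $Q$, then $\Delta\leq O_I$. Hence (a) follows from \eqref{mom}.

For (b), let $O=\E[O_I|\cE_J]$. Then $\Delta\leq O+2^{-mH_*}\Delta'$. In particular,
$$1+\Delta/\sigma\leq(1+O/\sigma+\sigma'/\sigma)(1+\Delta'/\sigma').$$
Proposition \ref{sigma} and the Cauchy-Schwarz inequality give
$$\E[\Psi'|\cE_I]\leq C(\sigma^{-1}+2^{-m\theta})^p\,\Psi.$$
Moreover, according to whether $O\leq\Delta/2$ or not,
$$\Psi'\leq\sigma'^{\,p+q}\big(2^{1-mH_*}/\Delta\big)^q+\sigma'^{\,p}(2O/\Delta)^{q+1}.$$
When $\Delta\geq\sigma$, we have $\Psi\geq2^{-q}\sigma^{p+q}\Delta^{-q}$, and so
$$\E[\Psi'|\cE_I]\leq C(2^{-mqH_*}+\sigma/\Delta)\,\Psi.$$
The constants do not depend on $m$. In view of \eqref{pq}, we obtain (b) by choosing first $m$, then $\sigma_0$, large enough.

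For (c), note that
$$(\sigma'+\Delta')\Psi'\leq\sigma'^{\,p+q}(1+\Delta')^{1-q}\leq CW\,(1+|X_{t_J}-y_S|_{|J|})^{1-q},$$
where $W=\sigma'^{\,p(1+q)}\big(1+\||J|^{-\bH}(X_{t_J}-x_J)\|_2^2\big)^q$. This variable belongs to a fixed $\mathcal P_r$. By Proposition \ref{sigma}, $\E[W^2|\cE_I]\leq C$ on $\{\sigma\leq\sigma_0\}$. Apply Proposition \ref{density} to $X_{t_J}$ with the weight $W$. As $q-1>N$, we get the bound $C|I|^{-D}|J|^D$. $\Box$

\medskip
The numbers $m$ and $\sigma_0$ are fixed from now on.

Let $A$ be a finite union of boxes of level $n$. Define the conductance $\cC(Q)$ of a box $Q$ of level $k$ as follows. It is $0$ if $Q\cap A=\emptyset$. Otherwise, $\cC(Q)=1/r_k$ if $k\geq n$, and
$$\frac1{\cC(Q)}=r_k+\frac1{\sum_{Q'}\cC(Q')}\quad\text{if }k<n,$$
where $Q'$ ranges over the children of $Q$. Put $c(Q)=r_k\cC(Q)\in[0,1]$. Then
\begin{equation}\label{cond}
\cC(Q)=(1-c(Q))\sum_{Q'}\cC(Q')\quad(k<n),\qquad c(Q')\leq2^Nc(Q).
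\end{equation}
The inequality is trivial if $c(Q)\geq\frac12$. Otherwise, it follows from the identity and from $r_{k+1}\leq2^{N-1}r_k$.

Fix a box $Q$ of level $k\leq n$ which meets $A$. On its descendants which meet $A$, down to level $n$, define $w$ by $w(Q)=1$ and $w(S')=w(S)(1-c(S))$ when $S'$ is a child of $S$. For $S$ of level $l$, set
$$\nu(S)=w(S)\cC(S),\qquad a(S)=r_l\nu(S)=w(S)c(S).$$
By \eqref{cond}, $\nu$ is additive over children, and has total mass $\cC(Q)$. It is the equilibrium measure of the tree. The number $a(S)=w(S)-w(S')$ is the potential spent at $S$.

Let $0<\delta\leq\frac12$, and suppose that $c(Q)<\delta$. Along each branch, we stop at the first box $S$ such that $c(S)\geq\delta$ or $w(S)\leq\frac12$. This happens at level $n$ at the latest. Let $\mathcal S$ be the family of the stopping boxes. It covers $A\cap Q$. We call $S\in\mathcal S$ {\it thick} if $c(S)\geq\delta$, and {\it thin} otherwise. Looking at the parent of $S$, we see that
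\begin{equation}\label{stop}
w(S)\geq\frac{1-\delta}2,\qquad c(S)\leq2^N\delta,\qquad\text{and hence}\qquad\sum_{S\in\mathcal S}\cC(S)\leq4\,\cC(Q).
\end{equation}
Given a cell $(I,Q)$, we finally define
$$g=\sum_{S\in\mathcal S}\frac{\nu(S)}{|S|}\mathbf 1_S,\qquad Z=\int_{I^*}g(X_s)\,ds,$$
where $|S|$ is the volume of $S$.

\begin{lem}\label{witness}
Given $K\geq1$ and $\eta>0$, there are $\delta,\epsilon>0$, independent of $A$, $n$, $I$ and $Q$, with the following property. If $c(Q)<\delta$, if $S\in\mathcal S$ is thin and of level $l$, and if $t\in I$, then on $\{\sigma_I\leq\sigma_0\}$,
$$\PP\big(|X_t-y_S|_{2^{-l}}\leq K,\ Z\leq\epsilon\ \big|\ \cE_I\big)\leq\eta\,v_l/v_k.$$
\end{lem}
\textbf{Proof}: Let $Q=Q_k,Q_{k+1},\dots,Q_l=S$ be the branch leading to $S$. Set
$$a_j=a(Q_j),\qquad b_j=w(Q_j)-\tfrac12+2^{N+2}\delta.$$
For $k\leq j<l$, we have $b_{j+1}=b_j-a_j$, $b_j\geq\delta$ and $a_j\leq b_j/2$. Moreover, $b_k\geq\frac12$ and $b_l\leq2^{N+2}\delta$. Therefore
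\begin{equation}\label{wiener}
\sum_{j=k}^{l-1}\frac{a_j}{b_j}\geq\frac12\log\frac{b_k}{b_l}\geq\frac12\log\frac1{2^{N+3}\delta}.
\end{equation}

Let $\mu_j$ be the measure with density $g\mathbf 1_{Q_j}$, for $j<l$. Its mass is $\nu(Q_j)$. We claim that
\begin{equation}\label{self}
\cT_j(\mu_j)\leq b_j\,\nu(Q_j).
\end{equation}
Indeed, $\cT_j(\mu_j)$ is the $\mu_j$-integral of $\sum_{i\geq j}r_i\mu_j(Q_i(z))$, where $Q_i(z)$ is the box of level $i$ containing $z$. Let $S'$ be the stopping box containing $z$. The levels above $S'$ contribute $w(Q_j)-w(S')$ to this sum. The other levels contribute $2a(S')$, since $g$ is constant on $S'$. By \eqref{stop}, the total is at most $b_j$.

Fix an integer $L_0\geq1$ with $2^{-L_0H_*}\leq\rho_0$. Let $L>L_0$ be an integer, to be chosen, with $K2^{-LH_*}\leq1$. The constants below do not depend on $K$, $L$ or $\delta$. From now on, the indices $i,j$ range over $[k+L,l-L]$. By \eqref{wiener},
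$$M:=\sum_j\frac{a_j}{b_j}\geq\frac12\log\frac1{2^{N+3}\delta}-2L.$$
We will take $\delta$ so small that $M\geq1$. Define
$$T_j=[t+2^{L_0-j},t+2^{L_0-j+1}]\subset I^*,\qquad Z_j=\int_{T_j}(g\mathbf 1_{Q_j})(X_s)\,ds.$$
Let $\mathcal B=\{y:|y-y_S|_{2^{-l}}\leq K\}$. If $y\in\mathcal B$, $z\in Q_j$ and $s\in T_j$, then $|z-y|_{2^{-j}}\leq2$, and so $|z-y|_{s-t}\leq2\rho_0$. By \eqref{pos},
$$m_j(y):=\int_{T_j}\int(s-t)^{-D}\varphi\big((s-t)^{-\bH}(z-y)\big)\,\mu_j(dz)\,ds\asymp a_j.$$
On $\{X_t\in\mathcal B\}$, we consider the average
$$U=\sum_j\pi_j\frac{Z_j}{m_j(X_t)},\qquad\pi_j=\frac{a_j}{Mb_j}.$$
The $T_j$ do not overlap, so that $U\leq CZ/\delta$. If $\epsilon$ is a small enough multiple of $\delta$, then $Z\leq\epsilon$ implies $U\leq\frac12$.

It remains to show that $U$ is usually close to $1$. For a variable $\Phi\geq0$, let $\E_y[\Phi]$ be $|I|^D$ times the density at $y$ of $\E[\Phi\,;X_t\in dy\,|\,\cE_I]$. Given $\eta_1>0$, Lemma \ref{factor} and \eqref{pos} show that, for $L$ large enough and almost every $y\in\mathcal B$,
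$$\Big|\frac{\E_y[Z_j]}{m_j(y)}-\E_y[1]\Big|\leq\eta_1,\qquad\Big|\frac{\E_y[Z_iZ_j]}{m_i(y)m_j(y)}-\E_y[1]\Big|\leq\eta_1\quad\text{if }|i-j|\geq L.$$
For the diagonal terms, we use \eqref{tail} at the times $t<s<s'$, with $s,s'\in T_j$. As $\Gamma_{j-L_0}\leq\Gamma_j+Cr_j$, Lemma \ref{energy} and \eqref{self} give
$$\E_y[Z_j^2]\leq Cr_j\iint\Gamma_{j-L_0}(z-z')\,\mu_j(dz)\mu_j(dz')\leq Cr_j\cT_j(\mu_j)\leq Ca_jb_j.$$
Now expand $(1-U)^2$, using $\sum_j\pi_j=1$. For the pairs with $|i-j|<L$, bound each product by the mean of the two squares. We obtain
$$\E_y[(1-U)^2]\leq3\eta_1+CL\sum_j\pi_j^2\,\frac{b_j}{a_j}=3\eta_1+\frac{CL}M.$$
The probability in the statement is thus at most
$$4|I|^{-D}\int_{\mathcal B}\E_y[(1-U)^2]\,dy\leq CK^N\Big(\eta_1+\frac LM\Big)\frac{v_l}{v_k}.$$
We conclude by choosing $\eta_1$, then $L$, then $\delta$. $\Box$

\medskip
We can now carry out the bootstrap. Let $\mathrm{Hit}(I,Q)$ be the event that $X(I)$ meets $A\cap Q$.

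\begin{prop}\label{boot}
There is a constant $C$, independent of $A$ and $n$, such that for every cell,
$$\PP(\mathrm{Hit}(I,Q)\,|\,\cE_I)\leq C\,c(Q)\,\Psi(I,Q).$$
\end{prop}
\textbf{Proof}: Let $\Lambda$ be the smallest constant for which this holds almost surely for all cells. It is finite, by Lemma \ref{weight}(a) and because $c$ takes finitely many values. Fix a cell $(I,Q)$ of level $k$ such that $Q$ meets $A$.

On $\{\sigma_I>\sigma_0\}\cup\{\Delta(I,Q)>\sigma_0\sigma_I\}$, we divide the cell into its subcells of level $k+m$. There are at most $2^{(N+1)m}$ of them, and each has $c(S)\leq2^{Nm}c(Q)$. The definition of $\Lambda$ and Lemma \ref{weight}(b) give
\begin{equation}\label{half}
\PP(\mathrm{Hit}(I,Q)|\cE_I)\leq\tfrac12\Lambda\,c(Q)\Psi(I,Q).
\end{equation}
On the complementary event, $\sigma_I\leq\sigma_0$ and $\Psi(I,Q)\geq(1+\sigma_0)^{-q}$. We will show that, on this event and for every $\eta>0$,
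\begin{equation}\label{goal}
\PP(\mathrm{Hit}(I,Q)|\cE_I)\leq(C_\eta+C\eta\Lambda)\,c(Q).
\end{equation}
For small $\eta$, \eqref{half} and \eqref{goal} yield $\Lambda\leq C+\Lambda/2$, which is the desired result.

Set $K_1=1/\eta$, and let $K$ be a large fixed multiple of $K_1$, specified below. Let $\delta,\epsilon$ be given by Lemma \ref{witness} for $K$ and $\eta K_1^{-p}$. If $c(Q)\geq\delta$, then \eqref{goal} is trivial. Assume that $c(Q)<\delta$.

By Proposition \ref{density}, $\E[Z|\cE_I]\leq C|I|^{1-D}\cC(Q)\leq Cc(Q)$. For $J\subset I$, let
$$N_J=\{\E[Z|\cE_J]\leq\epsilon/4\}.$$
The $\sigma$-fields $\cE_J$ are totally ordered and contain $\cE_I$. By Doob's inequality, the conditional probability that some $N_J$ fails is at most $Cc(Q)/\epsilon$. Hence
\begin{equation}\label{split}
\PP(\mathrm{Hit}(I,Q)|\cE_I)\leq\frac{Cc(Q)}\epsilon+\sum_{S\in\mathcal S}\sum_J\PP(\mathrm{Hit}(J,S)\cap N_J\,|\,\cE_I).
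\end{equation}
Here, if $S$ has level $l$, $J$ ranges over the $2^{l-k}$ intervals of length $2^{-l}$ in $I$.

If $S$ is thick, parts (a) and (c) of Lemma \ref{weight} bound each term by $Cv_l/v_k\leq C\delta^{-1}c(S)v_l/v_k$.

If $S$ is thin, we use $N_J\in\cE_J$ and the definition of $\Lambda$. Each term is at most
$$\Lambda\,c(S)\,\E[\Psi(J,S)\mathbf 1_{N_J}|\cE_I].$$
By Lemma \ref{weight}(c), the event $\{\sigma_J+\Delta(J,S)>K_1\}$ contributes at most $C\eta v_l/v_k$ to this expectation. On its complement, $\Psi(J,S)\leq K_1^p$. There, by \eqref{mom}, we also have
$$\PP(|X_{t_J}-y_S|_{2^{-l}}>K\,|\,\cE_J)\leq\tfrac14,$$
provided that $K/K_1$ is a large enough constant. On $N_J$, Markov's inequality gives $\PP(Z>\epsilon|\cE_J)\leq\frac14$. The contribution of the complement is therefore at most
$$2K_1^p\,\PP\big(|X_{t_J}-y_S|_{2^{-l}}\leq K,\ Z\leq\epsilon\,\big|\,\cE_I\big)\leq2\eta\,v_l/v_k,$$
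by Lemma \ref{witness}.

In both cases, each term of the sum in \eqref{split} is at most $(C_\eta+C\eta\Lambda)c(S)v_l/v_k$. Finally, $2^{l-k}c(S)v_l/v_k=r_k\cC(S)$, and the sum of these numbers over $\mathcal S$ is at most $4c(Q)$ by \eqref{stop}. This proves \eqref{goal}. $\Box$

\begin{theo}\label{main}
Let $X$ satisfy the standing assumption. There are $C,\rho_0>0$ such that, for every compact set $F\subset\R^N$,
$$\PP\big(X([1,2])\cap F\neq\emptyset\big)\leq C\,\Cp(F),$$
and, if $F\subset[-\rho_0,\rho_0]^N$,
$$\PP\big(X([1,2])\cap F\neq\emptyset\big)\geq C^{-1}\Cp(F).$$
\end{theo}
\textbf{Proof}: Let $A_n$ be the union of the boxes of level $n$ which meet $F$, and write $c_n$ for the corresponding function $c$. Let $Q$ be a box of level $0$ which meets $F$. Consider the measure $\nu$ started from $Q$, spread uniformly on each box of level $n$. Its mass is $c_n(Q)$, since $r_0=1$. Along each branch, the numbers $a(S)$ of levels $0$ to $n$ add up to $1$. Hence $\cT_0(\nu)\leq2c_n(Q)$.

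As $G\leq1+C\Gamma_0$, Lemma \ref{energy} shows that the probability measure $\nu/c_n(Q)$ has $G$-energy at most $C/c_n(Q)$. Its weak limit points are carried by $F$, and the energy is lower semicontinuous. Consequently,
$$\limsup_nc_n(Q)\leq C\,\Cp(F).$$
Now apply Proposition \ref{boot} with $I=[1,2]$, and sum over the finitely many such boxes $Q$. Since
$$\sum_Q\E[\Psi(I,Q)]\leq C\,\E[\sigma_I^{p+N}]\leq C,$$
the upper bound follows by letting $n\to\infty$.

The lower bound is the usual second moment argument. Let $\mu$ be a probability measure on $F$ with finite energy. Let $g_n$ be the density which is constant on the boxes of level $n$ and gives them the same masses as $\mu$. Put $Y_n=\int_1^2g_n(X_t)dt$. For large $n$, \eqref{pos} gives $\E[Y_n]\geq C^{-1}$. The two-point version of \eqref{tail} and Lemma \ref{energy} give
$$\E[Y_n^2]\leq C\iint\Gamma_0(x-y)g_n(x)g_n(y)\,dx\,dy\leq C\cT_0(\mu)\leq C\iint G(x-y)\,d\mu\,d\mu.$$
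The path meets $A_n$ with probability at least $\E[Y_n]^2/\E[Y_n^2]$. Let $n\to\infty$, use the continuity of the paths, and optimize over $\mu$. $\Box$

\begin{cor}\label{polar}
For every compact set $F\subset\R^N$,
$$\PP(X_t\in F\text{ for some }t>0)>0\quad\Longleftrightarrow\quad\Cp(F)>0.$$
In particular, points are polar if and only if $H_1+\dots+H_N\geq1$.
\end{cor}
\textbf{Proof}: The set $X([T,2T])$ has the law of $T^{\bH}X([1,2])$. The dilation $T^{-\bH}$ changes $G$, hence the capacity, by a factor bounded in terms of $T$. Apply the upper bound for $T=2^j$, $j\in\mathbb Z$, and the lower bound for one large $T$. A point has capacity zero exactly when $G(0)=\infty$, that is, when $D\geq1$. $\Box$

\begin{cor}\label{inter}
Consider $r\geq2$ independent processes in $\R^N$. Assume that each satisfies the standing assumption, and that all their exponents equal the same $H>1/N$. Their ranges over $(0,\infty)$ have a common point with positive probability if and only if
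$$r(NH-1)<NH.$$
\end{cor}
\textbf{Proof}: We follow Peres \cite{Peres}. Let $\beta=N-1/H$. Consider fractal percolation in a cube, where each dyadic subcube is retained with probability $2^{-\beta}$. By \cite{Lyons,Peres}, its limit set meets a compact subset of the cube with probability comparable to the Riesz capacity of order $\beta$ of that subset.

Condition on all the sets but one. By Theorem \ref{main} and scaling, we may replace the ranges, one at a time, with independent limit sets. This gives an upper bound in any cube and over any time intervals $[2^j,2^{j+1}]$. It gives a lower bound in a small cube over $[1,2]$.

Outside the faces of the dyadic cubes, the intersection of the $r$ limit sets is that of a fractal percolation with parameter $2^{-r\beta}$. The latter survives with positive probability if and only if $r\beta<N$. When $r\beta\geq N$, a first moment bound shows that the faces contain no common point either. $\Box$

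\medskip
\noindent\textbf{Remarks}:
\begin{itemize}
\item When all the exponents equal $H>1/N$, every compact set of finite $(N-1/H)$-dimensional Hausdorff measure has capacity zero, and is thus polar. An upper bound by Hausdorff measure cannot detect this. For $H=\frac12$, the processes of the class (S) have, in every chaos, the same compact polar sets as Brownian motion.
\item Two independent Hermite processes in $\R^3$, of any orders and with a common exponent $H$, meet with positive probability if and only if $H<\frac23$. For three planar ones, the condition is $H<\frac34$.
\item The proof uses the polynomial decay of Lemma \ref{decay} and the total order of the $\sigma$-fields $\cE_I$. We do not know whether Theorem \ref{main} holds for every kernel with properties 1, 2 and 3. For instance, the kernel $\int_0^t\|\mathbf s^*-\mathbf x\|_2^{H-\frac d2-1}ds$ of \cite{MO} satisfies neither (S) nor (C) when $d\geq2$.
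\end{itemize}

\end{document}
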